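\documentclass[11pt]{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Id}{Id}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\sc A characterization of symmetric Siegel domains by convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every bounded convex homogeneous domain in $\C^n$ is symmetric, which confirms a conjecture attributed to Gindikin. More generally, a Siegel domain, not assumed homogeneous or finite-dimensional, is biholomorphic to a bounded convex domain if and only if it is biholomorphic to a bounded symmetric domain. From a bounded convex realization we construct a gauge-reversing bijection of the underlying cone. By a theorem of Roelands--Tiersma the cone then comes from a JB-algebra, whose product we show to be automatically compatible with the hermitian map defining the domain. As an application, we characterize C*-algebras among operator systems by the existence of bounded convex realizations of their matrix upper half-planes.
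\end{abstract}

\section{Introduction}
A bounded domain is \emph{homogeneous} if its holomorphic automorphisms act transitively, and \emph{symmetric} if each of its points is an isolated fixed point of an involutive automorphism. Symmetric domains are homogeneous, and \'E.~Cartan \cite{Car35} asked about the converse. Piatetski-Shapiro \cite{PS59} found counterexamples, starting in dimension $4$. Every bounded symmetric domain can be realized as a bounded \emph{convex} domain, by the Harish-Chandra embedding. A conjecture usually attributed to Gindikin asserts that no other homogeneous domain can. Our first result is a proof of this conjecture.

\begin{theorem}\label{MAIN1}
Every bounded convex homogeneous domain in $\C^n$ is symmetric.
\end{theorem}

Nothing is assumed about the boundary of the domain. Boundedness cannot be dropped, because every bounded homogeneous domain is biholomorphic to a Siegel domain \cite{VGPS}, and Siegel domains are convex. Recall that these are the domains
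\[
S=\{(z,u)\in V_\C\oplus W:\ \Im z-Q(u,u)\in\Omega\},
\]
where $\Omega$ is the open cone of an order unit space $V$ and $Q$ is a positive hermitian map on a complex space $W$. We deduce Theorem~\ref{MAIN1} from the following result, in which homogeneity is not assumed and $V$ and $W$ may be infinite-dimensional.

\begin{theorem}\label{MAIN2}
Let $S$ be a Siegel domain over a complete order unit space $V$. Then $S$ is biholomorphic to a bounded convex domain in a complex Banach space if and only if it is biholomorphic to a bounded symmetric domain. In that case $V$ has a compatible JB-algebra structure.
\end{theorem}

The strategy comes from Tiersma's characterization of C*-algebras \cite{Tie26}, which has two stages. First a Jordan product is obtained from a \emph{gauge-reversing bijection} of the open cone, by the theorem of Roelands--Tiersma \cite{RT25} (due to Walsh \cite{Wal18} in finite dimensions). Then this product is shown to be compatible with the remaining structure, by checking a quadratic identity on projections and invoking the spectral theorem.

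We now outline the proof. Let $f$ map $S$ biholomorphically onto a bounded convex domain. The images of the translates $S+iy$, $y\in\Omega$, turn out to be convex as well, and this puts strong algebraic constraints on the tensor $\Gamma=(df)^{-1}d^2f$. The imaginary part of one of its components is a quadratic vector field on $V$, whose flow carries $\Omega$ order-isomorphically onto an open order interval. The reflection of this interval in its midpoint corresponds to a gauge-reversing bijection of $\Omega$, so $V$ is a JB-algebra. A second component of $\Gamma$ defines an action $\pi$ of $V$ on $W$, which automatically satisfies
\[
Q(\pi(x)u,\pi(x)u)=U_xQ(u,u).
\]
A last constraint on $\Gamma$ shows that the vector field $(1+z^2,\pi(z)u)$ is complete on $S$, and its flow provides the symmetry.

Theorem~\ref{MAIN1} should be compared with the work of Kai--Nomura \cite{KN05} and Kai \cite{Kai07}, which is the closest we know of. They proved that a homogeneous Siegel domain is symmetric if its image under a Cayley transform from a certain explicit family is convex; see also \cite{IK10} for the representative domain. These results concern specific realizations, whereas $f$ is arbitrary here. Kai \cite{Kai08} also discovered the link between symmetry of a homogeneous cone and order reversal. Frankel \cite{Fra89} proved that a bounded convex domain covering a compact manifold is symmetric, but by Hano's theorem \cite{Han57} a non-symmetric homogeneous domain has no such quotient. Mok--Tsai \cite{MT92} determined the convex realizations of irreducible domains of rank at least $2$ which are already known to be symmetric. In infinite dimensions, symmetric Siegel domains were related to JB-algebras in \cite{KU77,BKU78,Chu21}, where holomorphic or analytic symmetries are part of the hypothesis.

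Two of our tools have classical models. Applying the Schwarz lemma to averages formed in a convex image is the method of Suffridge \cite{Suf70}. The quadratic vector fields and the identities for $\pi$ that we arrive at are familiar from the finite-dimensional theory of Siegel domains \cite{KMO70,Sat80,Dor80}.

\section{Preliminaries}
This section collects what we need about order unit spaces, JB-algebras and Siegel domains. For holomorphic maps on Banach spaces we refer to \cite{Upm85}. The open upper half-plane is denoted $\HH$.

\subsection{Order unit spaces and order derivations}
Throughout, $(V,V_+,e)$ is a nonzero order unit space which is complete in its order unit norm, and $\Omega$ is the interior of $V_+$. We write $V_+^*$ for the cone of positive functionals, and extend these complex-linearly to $V_\C=V\oplus iV$. A \emph{state} is an $m\in V_+^*$ with $m(e)=1$. An element $y\in V$ lies in $V_+$ (resp.\ $\Omega$) if and only if $m(y)\ge0$ (resp.\ $m(y)>0$) for all states $m$.

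A bounded operator $\delta$ on $V$ is an \emph{order derivation} if $\exp(t\delta)$ is positive for all $t\in\R$.

\begin{theorem}[Evans--Hanche-Olsen]\label{EHO}
A bounded operator $\delta$ on $V$ is an order derivation if and only if $m(\delta y)=0$ for all $y\in V_+$ and $m\in V_+^*$ with $m(y)=0$.
\end{theorem}
\begin{proof}
See \cite{EHO79} or \cite[Prop.~1.108]{AS01}.
\end{proof}

In particular the order derivations form a real vector space containing $\Id$.

\begin{lemma}\label{prop}
Let $t\mapsto\delta(t)$ be a norm continuous path of order derivations. Then the solution operators of the equation $\dot y=\delta(t)y$ are order automorphisms of $V$. In particular they preserve $\Omega$.
\end{lemma}
\begin{proof}
A solution operator, forward or backward in time, is a norm limit of products of operators $\exp(h\delta(t_j))$ and is therefore positive. Its inverse is again a solution operator.
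\end{proof}

\subsection{JB-algebras}
A \emph{compatible JB-algebra structure} on $(V,V_+,e)$ is a JB-algebra product $\circ$ on $V$ with identity $e$ and cone of squares $V_+$. A bijection $\Phi\colon\Omega\to\Omega$ is \emph{gauge-reversing} if $x\le y\iff\Phi(y)\le\Phi(x)$ and $\Phi(\lambda x)=\lambda^{-1}\Phi(x)$ for all $x,y\in\Omega$ and $\lambda>0$. Inversion in a JB-algebra is an example.

\begin{theorem}[Roelands--Tiersma]\label{RT}
A complete order unit space has a compatible JB-algebra structure if and only if its open cone admits a gauge-reversing bijection.
\end{theorem}
\begin{proof}
See \cite[Thm.~1.1]{RT25}. The finite-dimensional case, which suffices for Theorem~\ref{MAIN1}, is in \cite{Wal18}.
\end{proof}

\begin{theorem}[Sch\"affer]\label{Sch}
An order automorphism of $\Omega$ which is homogeneous of degree $1$ extends to a linear automorphism of $V$.
\end{theorem}
\begin{proof}
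See \cite[Thm.~B]{Sch78}; another proof is given in \cite{RT25}.
\end{proof}

Let $V$ be a JB-algebra with identity $1$. We use the following standard facts \cite[Ch.~1--2]{AS03}. The maps $U_xa=2x\circ(x\circ a)-x^2\circ a$ are positive, and we put $U_{x,x'}=\frac12(U_{x+x'}-U_x-U_{x'})$. Each $m\in V_+^*$ satisfies $m(x\circ a)^2\le m(x^2)m(a^2)$. Consequently $a\mapsto x\circ a$ is an order derivation. The bidual $V^{**}$ is a JBW-algebra, and for a projection $r\in V^{**}$ the compressions $U_r$ and $U_{1-r}$ are complementary:
\begin{equation}\label{compl}
a\ge0\text{ and }U_{1-r}a=0\quad\Longrightarrow\quad U_ra=a.
\end{equation}
If $x\in V$ has spectrum $\sigma$, we identify the closed unital subalgebra generated by $x$ with the algebra $C(\sigma)$ of real continuous functions. The inclusion extends to a homomorphism from the bounded real Borel functions $B(\sigma)$ into $V^{**}$.

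Finally, by \cite{BKU78} the elements of the tube $V+i\Omega$ are invertible in the Jordan algebra $V_\C$, the map $z\mapsto-z^{-1}$ is an automorphism of the tube, and the tube is biholomorphic to the open unit ball of the JB*-algebra $V_\C$.

\subsection{Siegel domains}
Let $W$ be a complex Banach space, possibly zero. Let $Q\colon W\times W\to V_\C$ be a bounded map, linear in the first variable, with $Q(u',u)=\overline{Q(u,u')}$. We abbreviate $Q(u)=Q(u,u)$ and assume that $Q(u)\in V_+\setminus\{0\}$ for $u\neq0$. For $m\in V_+^*$ the form $m\circ Q$, written $mQ$, is a semi-inner product on $W$. Hence
\begin{equation}\label{CS}
mQ(c)=0\quad\Longrightarrow\quad mQ(c,u)=0\text{ for all }u\in W.
\end{equation}
We regard $V_\C$ and $W$ as subspaces of $Z=V_\C\oplus W$.

\begin{definition}
Put $\rho(z,u)=\Im z-Q(u)$. The set $S=\{p\in Z:\rho(p)\in\Omega\}$ is called a \emph{Siegel domain} over $V$. A \emph{(bounded) convex realization} of $S$ is a biholomorphic map of $S$ onto a (bounded) convex domain in a complex Banach space.
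\end{definition}

The dilations $\theta_t(z,u)=(tz,\sqrt t\,u)$, $t>0$, are automorphisms of $S$. So are the maps
\begin{equation}\label{heis}
(z,u)\mapsto(z+x+2iQ(u,c)+iQ(c),\,u+c),\qquad x\in V,\ c\in W,
\end{equation}
which act transitively on each level set of $\rho$. For $m\in V_+^*$ and $u'\in W$ we define a complex-linear functional on $Z$ by
\[
m_{u'}(z,u)=m\bigl(z-2iQ(u,u')\bigr).
\]
Expanding $Q(u-u')$ gives
\begin{equation}\label{supp}
\Im m_{u'}(z,u)+mQ(u')=m(\rho(z,u))+mQ(u-u').
\end{equation}
In particular, the derivative of $m\circ\rho$ at a point $(z,u)$ is $\Im m_u$.

\begin{theorem}[Vinberg--Gindikin--Piatetski-Shapiro]\label{VGPS}
Every bounded homogeneous domain in $\C^n$ is biholomorphic to a Siegel domain.
\end{theorem}
\begin{proof}
See \cite{VGPS}.
\end{proof}

\begin{theorem}[Kaup]\label{Kaup}
Every bounded symmetric domain in a complex Banach space is biholomorphic to the open unit ball of a complex Banach space.
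\end{theorem}
\begin{proof}
See \cite{Kau83}.
\end{proof}

\section{Convex realizations of Siegel domains}
In this section we fix a convex realization $f$ of $S$ and derive the constraints on its second derivative. For $p,p'\in S$ and $v,w\in Z$ put
\[
M(p,p')=f^{-1}\bigl(\tfrac12f(p)+\tfrac12f(p')\bigr),\qquad \Gamma_p(v,w)=(df_p)^{-1}\bigl(d^2f_p(v,w)\bigr).
\]
The map $M\colon S\times S\to S$ is holomorphic and $M(p,p)=p$. The map $\Gamma_p\colon Z\times Z\to Z$ is bounded, symmetric and complex bilinear, and depends holomorphically on $p$. Its components in $V_\C$ and $W$ are denoted $\Gamma_p^V$ and $\Gamma_p^W$. If $\gamma$ is a smooth curve with $\gamma(0)=p$ and $\gamma'(0)=v$, Taylor's formula gives
\begin{equation}\label{taylor}
M(\gamma(t),\gamma(-t))=p+\tfrac{t^2}{2}\bigl(\gamma''(0)+\Gamma_p(v,v)\bigr)+o(t^2).
\end{equation}

\begin{lemma}\label{horo}
Let $y\in\Omega$ and $p_1,p_2\in S$. If $\rho(p_1)\ge y$ and $\rho(p_2)\ge y$, then $\rho(M(p_1,p_2))\ge y$.
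\end{lemma}
\begin{proof}
Let $m$ be a state and let $u'$ be the $W$-component of $M(p_1,p_2)$. By \eqref{supp}, the pluriharmonic function
\[
H(p,p')=\Im m_{u'}(M(p,p'))+mQ(u')
\]
is positive on $S\times S$, and $H(p_1,p_2)=m(\rho(M(p_1,p_2)))$. For $\zeta\in\HH$ the points $p_j(\zeta)=p_j+(\zeta-i)y$ satisfy $\rho(p_j(\zeta))\ge(\Im\zeta)y$, so they lie in $S$. Harnack's inequality on $\HH$ yields
\begin{equation}\label{harn}
H(p_1,p_2)\ge t^{-1}H(p_1(it),p_2(it)),\qquad t\ge1.
\end{equation}
Let $o=(iy,0)$. The functions $H_t(p,p')=t^{-1}H(\theta_tp,\theta_tp')$ are positive and pluriharmonic on $S\times S$. As $t\to\infty$ we have
\[
H_t(o,o)=m(y)+t^{-1}mQ(u')\to m(y)\qquad\text{and}\qquad\theta_t^{-1}p_j(it)\to o.
\]
Harnack's inequality, applied on the complex lines through the centre of a fixed ball about $(o,o)$, now shows that the right hand side of \eqref{harn} tends to $m(y)$. Thus $m(\rho(M(p_1,p_2)))\ge m(y)$ for every state $m$.
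\end{proof}

\begin{lemma}\label{psd}
Let $p=(z,u)\in S$, and let $m\in V_+^*$ and $y\in V_+$ satisfy $m(y)=0$. On the real subspace
\[
N=\{(x+isy+2iQ(c,u),\,c):x\in V,\ s\in\R,\ c\in W\}
\]
of $Z$, the symmetric real bilinear form
\[
q(v,v')=\Im m_u(\Gamma_p(v,v'))+2\Re mQ(c,c')
\]
is positive semidefinite. Here $c$ and $c'$ are the $W$-components of $v$ and $v'$.
\end{lemma}
\begin{proof}
For $v=(x+isy+2iQ(c,u),c)$ consider the curve $\gamma(t)=p+tv+t^2(iQ(c),0)$. One computes that $\rho(\gamma(t))=\rho(p)+tsy$. For small $t$, both $\rho(\gamma(t))$ and $\rho(\gamma(-t))$ therefore dominate the element $\rho(p)-|ts|y$ of $\Omega$. Since $m(y)=0$, Lemma~\ref{horo} gives
\[
m\bigl(\rho(M(\gamma(t),\gamma(-t)))\bigr)\ge m(\rho(p)).
\]
By \eqref{taylor} it follows that $\Im m_u(\gamma''(0)+\Gamma_p(v,v))\ge0$, and the left hand side is $q(v,v)$.
\end{proof}

\begin{theorem}\label{constr}
Let $p\in S$, $w\in Z$ and $m\in V_+^*$.\\
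(1) If $y\in V_+$ and $m(y)=0$, then $m(\Gamma^V_p(y,w))=0$ and $mQ(\Gamma^W_p(y,w))=0$.\\
(2) If $c\in W$ and $mQ(c)=0$, then $mQ\bigl(\Gamma_p^W(Q(c,u'),w),u'\bigr)=0$ for all $u'\in W$.
\end{theorem}
\begin{proof}
Put $v(u')=(y,0)$ in case (1). In case (2) put $v(u')=(2iQ(c,u'),c)$ and $y=0$. Write $p=(z,u)$ and $v=v(u)$. In both cases the space $N$ of Lemma~\ref{psd} contains the complex line $\C v$, and
\[
q(\zeta v,\zeta v)=\Im\bigl(\zeta^2m_u(\Gamma_p(v,v))\bigr),\qquad\zeta\in\C.
\]
This expression is nonnegative for all $\zeta$, so it vanishes. The Cauchy--Schwarz inequality for $q$ and \eqref{CS} give $\Im(\zeta\,m_u(\Gamma_p(v,v')))=0$ for all $\zeta\in\C$ and $v'\in N$. As $N$ spans $Z$ over $\C$, we conclude that the function
\[
G(p,u')=m_{u'}\bigl(\Gamma_p(v(u'),w)\bigr)
\]
vanishes whenever $u'$ is the $W$-component of $p$.

We claim that $G=0$. Fix $p=(z,u)$ and $d\in W$. The function $(\alpha,\beta)\mapsto G((z,u+\alpha d),u+\bar\beta d)$ is holomorphic near $0\in\C^2$ and vanishes for $\beta=\bar\alpha$, so it vanishes near $0$. It is a polynomial in $\beta$, so we may take $(\alpha,\beta)=(0,1)$, which proves the claim.

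Now $t\mapsto G(p,tu')$ is a polynomial in $t\in\R$, all of whose coefficients are zero. In case (1) these are $m(\Gamma_p^V(y,w))$ and $-2i\,mQ(\Gamma^W_p(y,w),u')$, and we take $u'=\Gamma^W_p(y,w)$. In case (2) the coefficient of $t^2$ is $4\,mQ(\Gamma_p^W(Q(c,u'),w),u')$.
\end{proof}

So far the realization was allowed to be unbounded. Boundedness makes $\Gamma$ nondegenerate.

\begin{lemma}\label{nondeg}
Suppose $f$ is bounded. Let $y\in\Omega$ and let $\Lambda$ be a bounded complex-linear functional on $Z$. If $\Lambda(\Gamma_{(ity,0)}(y,w))=0$ for all $t\ge1$ and $w\in Z$, then $\Lambda=0$.
\end{lemma}
\begin{proof}
The invertible operators $J_t=df_{(ity,0)}$ satisfy $\dot J_t=iJ_t\Gamma_{(ity,0)}(y,\cdot)$. Hence the derivative of $\Lambda J_t^{-1}$ is $-i\Lambda\Gamma_{(ity,0)}(y,\cdot)J_t^{-1}=0$, and $\Lambda=\Lambda J_1^{-1}J_t$ for all $t\ge1$. If $S$ contains the ball of radius $\varepsilon$ about $(iy,0)$, then by dilation it contains the ball of radius $\varepsilon\sqrt t$ about $(ity,0)$. The Cauchy estimates give $\norm{J_t}\to0$, so $\Lambda=0$.
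\end{proof}

\begin{corollary}\label{Pcor}
Suppose $f$ is bounded, and define $P\colon V\times V\to V$ by $P(x,x')=\Im\Gamma^V_{(ie,0)}(x,x')$. Then $P(x,\cdot)$ is an order derivation for every $x\in V$, and $P(e,e)\in\Omega$.
\end{corollary}
\begin{proof}
The first assertion follows from Theorems~\ref{constr}(1) and \ref{EHO}. For the second, let $m$ be a state and put
\[
F_w(\zeta)=m\bigl(\Gamma^V_{(\zeta e,0)}(e,w)\bigr),\qquad\zeta\in\HH,\ w\in Z.
\]
We apply Lemma~\ref{psd} with $p=(\zeta e,0)$ and $y=0$, so that $N=V\oplus W$. It shows that $\Im F_e\ge0$. We must prove that $m(P(e,e))=\Im F_e(i)$ is nonzero.

Suppose it is zero. Then $\Im F_e=0$ on $\HH$ by the minimum principle, and the Cauchy--Schwarz inequality for $q$ gives $\Im F_w=0$ for all $w\in V\oplus W$. Each of these functions $F_w$ is thus a real constant. For $c\in W$ we get $F_c=0$, because $F_{ic}=iF_c$.

To treat $V$, let $x\in V$ with $\norm x\le1$, let $t>0$ and put $p=(ite,0)$. The function
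\[
\lambda\mapsto m_0\bigl(M(p+\lambda tx,p-\lambda tx)\bigr)=it+\tfrac12t^2m(\Gamma_p^V(x,x))\lambda^2+\cdots
\]
maps the unit disc into $\HH$. Carath\'eodory's coefficient inequality yields $|m(\Gamma^V_p(x,x))|\le4/t$. By polarization $F_x(it)\to0$ as $t\to\infty$, so $F_x=0$.

It follows that $F_w=0$ for all $w\in Z$. This contradicts Lemma~\ref{nondeg} for $\Lambda=m_0$ and $y=e$.
\end{proof}

\section{JB-algebra structures on Siegel domains}
The two results of this section are order-theoretic and make no reference to $f$. The first produces a Jordan product on $V$, and the second relates it to $Q$.

\subsection{Construction of a gauge-reversing bijection}

\begin{theorem}\label{JB}
Let $P\colon V\times V\to V$ be a bounded symmetric bilinear map such that $P(x,\cdot)$ is an order derivation for every $x\in V$ and $P(e,e)\in\Omega$. Then $\Omega$ admits a gauge-reversing bijection. Moreover, there exists $b\in\Omega$ such that $P$ is the product of a compatible JB-algebra structure on $(V,V_+,b)$.
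\end{theorem}
\begin{proof}
Let $\psi_t$ be the local flow of $\dot y=-P(y,y)$ on $V$. Solutions can be continued as long as they remain bounded, and $\psi_t(sy)=s\psi_{st}(y)$ for $s>0$. The difference of two solutions $y_1,y_2$ solves $\dot a=-P(y_1+y_2,a)$. By Lemma~\ref{prop}, the relations $y_1\le y_2$ and $y_2-y_1\in\Omega$ are therefore preserved in both directions of time. Furthermore, if $y(t)$ is a solution and $w=P(y,y)$, differentiation shows that
\begin{equation}\label{var}
w(t)\ \text{ and }\ y(t)-tw(t)\ \text{ both solve }\ \dot a=-2P(y(t),a).
\end{equation}

\noindent\textbf{Step 1.} There exists $b\in\Omega$ with $P(b,b)=b$.\\
Let $y(t)=\psi_t(e)$. Comparison with the zero solution gives $y(t)\in\Omega$. By \eqref{var} also $w(t)\in\Omega$, so $y(t)$ decreases and exists for all $t\ge0$. Choose $\kappa\ge1$ with $\kappa^{-1}w(0)\le e\le\kappa w(0)$. By \eqref{var} and Lemma~\ref{prop},
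\[
\kappa^{-1}w\le y-tw\le\kappa w\qquad\text{for all }t\ge0.
\]
Since $\dot y=-w$, this says that $(t+\kappa^{-1})y(t)$ increases and $(t+\kappa)y(t)$ decreases. In particular $\norm{y(t)}=O(1/t)$. The order intervals $[(t+\kappa^{-1})y(t),(t+\kappa)y(t)]$ are thus nested, with diameters tending to $0$. Hence $ty(t)$ converges to an element $b\ge\kappa^{-1}e$. Finally $0\le ty-t^2w\le\kappa tw\le\kappa y\to0$, so $P(b,b)=\lim t^2w(t)=b$.

\noindent\textbf{Step 2.} The map $\psi=\psi_1$ is an order isomorphism of $\Omega$ onto $I=\Omega\cap(b-\Omega)$.\\
We have $\psi_t(sb)=\frac{s}{1+ts}b$. Each $y\in\Omega$ lies between two positive multiples of $b$, so by comparison $\psi_t(y)$ exists for all $t\ge0$ and $\psi(y)\in I$. Each $y\in I$ satisfies $s_1b\le y\le s_2b$ with $0<s_1\le s_2<1$, so $\psi_{-1}(y)$ exists and lies in $\Omega$. Both $\psi_1$ and $\psi_{-1}$ preserve the order.

\noindent\textbf{Step 3.} We have $P(b,\cdot)=\Id$.\\
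Put $K(y)=y-P(y,y)$. Taking $t=1$ in \eqref{var} shows that $K(\psi(y))\in\Omega$ for $y\in\Omega$, that is, $K(I)\subset\Omega$. Let $\delta=2P(b,\cdot)-2\Id$, an order derivation with $\delta b=0$. For $x\in\Omega$ and small $s>0$ we have $b-sx\in I$ and
\[
K(b-sx)=s(x+\delta x)-s^2P(x,x).
\]
Letting $s\to0$ shows that $\Id+\delta$ is positive. The positive maps $\Id+\delta$ and $\exp(t\delta)$, $t\in\R$, all fix $b$, so they are contractions for the order unit norm of $b$. Every $\lambda$ in the complex spectrum of $\delta$ therefore satisfies $|1+\lambda|\le1$ and $\Re\lambda=0$, which forces $\lambda=0$. By Gelfand's theorem, a doubly power bounded operator with spectrum $\{1\}$ is the identity. Thus $\exp(t\delta)=\Id$ for all $t$, and $\delta=0$.

\noindent\textbf{Step 4.} The map $\Phi(y)=\psi^{-1}(b-\psi(y))$ is a gauge-reversing bijection of $\Omega$.\\
It is an order-anti-isomorphism by step 2. From $\psi(sy)=s\psi_s(y)$ we see that $t\mapsto\psi(\exp(t)y)$ is an integral curve of the vector field $K$. Step 3 gives $K(b-a)=K(a)$ for all $a\in V$, so $t\mapsto b-\psi(\exp(-t)y)$ is an integral curve of $K$ as well. It starts at $\psi(\Phi(y))$, whence
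\[
b-\psi(\exp(-t)y)=\psi(\exp(t)\Phi(y)).
\]
This means that $\Phi$ is homogeneous of degree $-1$.

\noindent\textbf{Step 5.} Identification of the product.\\
By Theorem~\ref{RT} there is a compatible JB-algebra structure on $(V,V_+,b)$. Theorem~\ref{Sch} shows that $\Phi(y)=g(y^{-1})$ for a linear automorphism $g$, and $g(b)=b$ because $\psi(b)=b/2$. Since $\psi(a)=a+O(\norm a^2)$ near $0$, for fixed $y\in\Omega$ and $s\to\infty$ we have
\[
\psi_s(y)=s^{-1}\psi(sy)=s^{-1}\bigl(b-\psi(s^{-1}\Phi(y))\bigr)=s^{-1}b-s^{-2}\Phi(y)+O(s^{-3}).
\]
Comparing the coefficients of $s^{-2}$ in $\psi_s(\psi_t(y))=\psi_{s+t}(y)$ yields $\Phi(\psi_t(y))=\Phi(y)+tb$ for $t\ge0$. Therefore $\psi_t(y)=(y^{-1}+tb)^{-1}$. Differentiating at $t=0$ gives $P(y,y)=y^2$ on $\Omega$, hence on $V$.
\end{proof}

\subsection{Automatic compatibility}
In this subsection $V$ is a JB-algebra with identity $1$.

\begin{definition}
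A bounded real-linear map $R\colon V\to W$ is \emph{local} if $mQ(Ry)=0$ for all $y\in V_+$ and $m\in V_+^*$ with $m(y)=0$.
\end{definition}

By \eqref{CS} the local maps form a complex vector space. As $V$ may have no nontrivial projections, we first explain how to evaluate $R$ on spectral projections.

Fix $x\in V$ with spectrum $\sigma$. For $m\in V_+^*$ let $H_m$ be the Hilbert space obtained from the semi-inner product $mQ$ on $W$, and let $R_m\colon C(\sigma)\to H_m$ be the map induced by $R$. Since $H_m$ is reflexive, the second adjoint extends $R_m$ to $B(\sigma)$ with the same norm. For each $\xi\in H_m$ the functional $g\mapsto\langle R_mg,\xi\rangle$ is integration against a regular complex measure $\mu_\xi$ on $\sigma$. In particular, $R_m$ sends bounded pointwise convergent sequences to weakly convergent ones.

For $g,h\in B(\sigma)$ the function $m\mapsto\langle R_mg,R_mh\rangle$ is additive and positively homogeneous on $V_+^*$. Indeed, this is clear for continuous $g,h$, and it persists under bounded pointwise sequential limits in one variable at a time. Its modulus is at most a constant times $\norm m\norm g\norm h$. We thus obtain a bounded real bilinear map
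\[
\Theta\colon B(\sigma)\times B(\sigma)\to(V^{**})_\C,\qquad m(\Theta(g,h))=\langle R_mg,R_mh\rangle,
\]
which equals $Q(Rg,Rh)$ for continuous $g,h$. The next proof follows the pattern of \cite[Thm.~3.2]{Tie26}.

\begin{theorem}[Automatic compatibility]\label{compat}
If $R\colon V\to W$ is local, then $Q(Rx)=U_xQ(R1)$ for all $x\in V$.
\end{theorem}
\begin{proof}
Fix $x$ and keep the above notation. Let $r=1_E$ for a Borel set $E\subset\sigma$. We claim that
\begin{equation}\label{locproj}
m\in V_+^*\text{ and }m(r)=0\quad\Longrightarrow\quad R_mr=0.
\end{equation}
Assume first that $m(1-1_F)=0$ for some compact set $F\subset\sigma\setminus E$. By locality, $R_m$ annihilates every nonnegative continuous function vanishing on $F$. So all the measures $\mu_\xi$ are concentrated on $F$, and $R_mr=0$.

In general, choose compact sets $F_n\subset\sigma\setminus E$ such that $r_n=1-1_{F_n}$ satisfies $m(r_n)\to0$. The first case applies to $m_n=m\circ U_{1-r_n}$. The identity $a-U_{1-r_n}a=r_n\circ(3a-2r_n\circ a)$ and the Cauchy--Schwarz inequality show that $m_n\to m$ in norm. Hence $\norm{R_mr}^2=m(\Theta(r,r))=\lim m_n(\Theta(r,r))=0$, proving \eqref{locproj}.

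Applying \eqref{locproj} to the projection $1-r$ and the functionals $m\circ U_r$ gives $U_r\Theta(1,1)=U_r\Theta(r,r)$. Applying it to $r$ and the functionals $m\circ U_{1-r}$ gives $U_{1-r}\Theta(r,r)=0$. Since $\Theta(r,r)\ge0$, it follows from \eqref{compl} that
\[
\Theta(r,r)=U_r\Theta(1,1).
\]
Thus the continuous quadratic maps $g\mapsto\Theta(g,g)$ and $g\mapsto U_g\Theta(1,1)$ agree on all indicator functions. A sum of two disjointly supported indicator functions is again one, so by polarization the maps agree on simple functions. By continuity they agree at $x$.
\end{proof}

\section{Proof of main results}
Let $f$ be a bounded convex realization of $S$. By Corollary~\ref{Pcor} and Theorem~\ref{JB}, $V$ is a JB-algebra with cone of squares $V_+$, and we write $1\in\Omega$ for its identity. We prove two lemmas in this setting and then construct the symmetry.

\begin{lemma}\label{rep}
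There is a bounded complex-linear map $\pi$ from $V_\C$ to the bounded operators on $W$, with $\pi(1)=\Id$, having the following properties.\\
(1) For each $u\in W$ the map $V\to W$, $x\mapsto\pi(x)u$ is local.\\
(2) For all $x,x'\in V$, $z\in V_\C$ and $u,u'\in W$,
\begin{align}
Q(\pi(x)u,\pi(x')u')+Q(\pi(x')u,\pi(x)u')&=2U_{x,x'}Q(u,u'),\label{rep1}\\
Q(\pi(z)u,u')+Q(u,\pi(\bar z)u')&=2z\circ Q(u,u').\label{rep2}
\end{align}
(3) If $m\in V_+^*$ and $c\in W$ satisfy $mQ(c)=0$, then $m(Q(c,u')^2)=0$ for all $u'\in W$.
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the complex linear span of the maps $x\mapsto\Gamma^W_p(x,w)$ on $V$, where $p\in S$ and $w\in Z$. Its members are local by Theorem~\ref{constr}(1). The subspace $W_0=\{R1:R\in\mathcal R\}$ is dense in $W$: if a bounded functional $\lambda$ annihilates it, then Lemma~\ref{nondeg} applies to $\Lambda(z,u)=\lambda(u)$ and $y=1$.

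For $u\ne0$ the points $(ie,\zeta u)$ with $|\zeta|<\norm{Q(u)}^{-1/2}$ lie in $S$. Since $f$ is bounded and $df_{(ie,0)}$ is invertible, the Cauchy estimates give $\norm u^2\le C\norm{Q(u)}$ with $C$ independent of $u$. Combined with Theorem~\ref{compat}, this shows that $\norm{Rx}\le C'\norm x\norm{R1}$ for all $R\in\mathcal R$ and $x\in V$. Therefore
\[
\pi(x)(R1)=Rx
\]
is well defined and extends to a bounded complex-linear operator on $W$. We extend $\pi$ complex-linearly to $V_\C$, so that
\begin{equation}\label{GammaW}
\Gamma_p^W(z,w)=\pi(z)\Gamma_p^W(1,w),\qquad z\in V_\C.
\end{equation}

Property (1) and the identity $Q(\pi(x)u)=U_xQ(u)$ hold for $u\in W_0$, hence for all $u$ by continuity. Polarizing in $u$ and in $x$ gives \eqref{rep1}. Setting $x'=1$ gives \eqref{rep2} for real $z$, and both sides of \eqref{rep2} are complex-linear in $z$.

For (3), put $z=Q(c,u')$. Theorem~\ref{constr}(2) and \eqref{GammaW} show that $mQ(\pi(z)d,u')=0$ for all $d\in W_0$, hence for all $d\in W$. We take $d=c$. As $mQ(c,\pi(\bar z)u')=0$ by \eqref{CS}, equation \eqref{rep2} gives $m(z^2)=0$.
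\end{proof}

\begin{lemma}\label{real}
For every $u\in W$ we have $\Im Q(\pi(Q(u))u,u)=0$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the spectrum of $x=Q(u)$, and let $R$ be the local map $a\mapsto\pi(a)u$. Take $g,h\ge0$ in $C(\sigma)$ with $gh=0$. By \eqref{rep1} we have $\Re Q(Rg,Rh)=U_{g,h}x=ghx=0$, so $Q(Rg,Rh)=is$ with $s\in V$. Parts (1) and (3) of Lemma~\ref{rep} show that $m(s^2)=0$ for each $m\in V_+^*$ with $m(g)=0$. Exchanging $g$ and $h$, the same holds if $m(h)=0$.

Let $r$ be the indicator function of $\{g>0\}$. Then $U_{1-r}g=0$ and $U_rh=0$, so the preceding paragraph gives $U_{1-r}s^2=0$ and $U_rs^2=0$. By \eqref{compl} we get $s^2=0$. Hence $Q(Rg,Rh)=0$.

Now fix $m\in V_+^*$. We have shown that $\langle R_mg,R_mh\rangle=0$ for all such $g,h$. Taking decreasing limits in each variable, we find that $\langle R_m1_E,R_m1_F\rangle=0$ for disjoint compact sets $E,F\subset\sigma$. By regularity of the measures $\mu_\xi$ this extends to disjoint Borel sets. Consequently $\langle R_m1_E,R_m1\rangle=\norm{R_m1_E}^2$ is real for every Borel set $E$. Approximating $x$ by simple functions shows that $mQ(Rx,R1)$ is real. Since $m$ was arbitrary, the lemma follows.
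\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN2}]
One implication is Theorem~\ref{Kaup}. Conversely, suppose that $S$ has a bounded convex realization $f$. By Corollary~\ref{Pcor} and Theorem~\ref{JB} the cone $\Omega$ admits a gauge-reversing bijection, so the last assertion follows from Theorem~\ref{RT}. With $\pi$ as in Lemma~\ref{rep}, we show that $S$, and hence the bounded domain $f(S)$, is symmetric.

\noindent\textbf{Step 1.} $S$ is homogeneous.\\
Let $x\in V$. Along the linear flow $\dot z=2x\circ z$, $\dot u=\pi(x)u$ we have $\dot\rho=2x\circ\rho$ by \eqref{rep2}, so this flow preserves $S$. At time $1$ it sends $o=(i1,0)$ to $(i\exp(2x),0)$. Every element of $\Omega$ has the form $\exp(2x)$, and the maps \eqref{heis} are transitive on the level sets of $\rho$. So the orbit of $o$ is all of $S$.

\noindent\textbf{Step 2.} The system $\dot z=1+z^2$, $\dot u=\pi(z)u$ is complete on $S$.\\
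Let $(z_0,u_0)\in S$, so that $z_0\in V+i\Omega$. The first equation has the global solution
\[
z(t)=\bigl((\sin t)1+(\cos t)z_0\bigr)\circ\bigl((\cos t)1-(\sin t)z_0\bigr)^{-1}.
\]
It stays in $V+i\Omega$, being obtained from $z_0$ by real translations, positive dilations and the map $z\mapsto-z^{-1}$. The second equation is then linear, so $u(t)$ also exists for all $t\in\R$. Write $z=x+iy$ and $\rho=y-Q(u)$. Using first \eqref{rep2} and then Lemma~\ref{real}, we obtain
\begin{align*}
\dot\rho&=2x\circ y-2\Re Q(\pi(x)u,u)+2\Im Q(\pi(y)u,u)\\
&=2x\circ\rho+2\Im Q(\pi(y)u,u)\\
&=2x\circ\rho+2\Im Q(\pi(\rho)u,u).
\end{align*}
Thus $\dot\rho=\delta(t)\rho$, where $\delta(t)a=2x(t)\circ a+2\Im Q(\pi(a)u(t),u(t))$. By Lemma~\ref{rep}(1), \eqref{CS} and Theorem~\ref{EHO}, each $\delta(t)$ is an order derivation. Lemma~\ref{prop} now shows that $\rho(t)\in\Omega$ for all $t\in\R$.

\noindent\textbf{Step 3.} There is a symmetry at $o$.\\
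By step 2 the flow $\chi_t$ of the system consists of holomorphic automorphisms of $S$. It fixes $o$, where the linearized system is $\dot z=2iz$, $\dot u=iu$. At time $\pi/2$ the derivative of the flow at $o$ is therefore $(z,u)\mapsto(-z,iu)$. Composing $\chi_{\pi/2}$ with the automorphism $(z,u)\mapsto(z,iu)$ gives an automorphism $s$ with $s(o)=o$ and $ds_o=-\Id$. Since $S$ is biholomorphic to a bounded domain, Cartan's uniqueness theorem gives $s^2=\Id$. The fixed point $o$ is isolated because $ds_o-\Id$ is invertible. By step 1, conjugating $s$ provides a symmetry at every point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN1}]
Let $D\subset\C^n$ be a bounded convex homogeneous domain. By Theorem~\ref{VGPS} it is the image of a bounded convex realization of a Siegel domain. By Theorem~\ref{MAIN2} it is biholomorphic to a bounded symmetric domain, and so it is symmetric itself.
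\end{proof}

Taking $W=0$ gives a characterization of JB-algebras in which no automorphisms are postulated.

\begin{corollary}\label{tube}
A complete order unit space $V$ has a compatible JB-algebra structure if and only if the tube $V+i\Omega$ is biholomorphic to a bounded convex domain.
\end{corollary}
\begin{proof}
Sufficiency is contained in Theorem~\ref{MAIN2}. Conversely, the tube of a JB-algebra is biholomorphic to the open unit ball of $V_\C$ by \cite{BKU78}.
\end{proof}

\begin{example}
The tube $\{z\in\C^3:\Im z_3>|\Im z_1|+|\Im z_2|\}$ is convex. It is also biholomorphic to a bounded domain, since in suitable linear coordinates it lies in $\HH^3$. By Corollary~\ref{tube} it has no realization which is bounded and convex at once. Indeed, its cone has exactly four extreme rays, while the cone of a three-dimensional JB-algebra has three or infinitely many.
\end{example}

We close by combining our result with \cite[Thm.~4.2]{Tie26}. For a complete complex unital operator system $E$ and $n\ge2$, that theorem states that $E$ is unitally $n$-order isomorphic to a C*-algebra precisely when the open cone $M_n(E)_+^\circ$ admits a gauge-reversing bijection. It also states that $E$ is unitally completely order isomorphic to a C*-algebra precisely when this happens for arbitrarily large $n$. Put
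\[
\HH_n(E)=\{z\in M_n(E):\Im z\in M_n(E)^\circ_+\}.
\]

\begin{theorem}
Let $E$ be a complete complex unital operator system.\\
(1) For $n\ge2$, $E$ is unitally $n$-order isomorphic to a C*-algebra if and only if $\HH_n(E)$ is biholomorphic to a bounded convex domain.\\
(2) $E$ is unitally completely order isomorphic to a C*-algebra if and only if $\HH_n(E)$ is biholomorphic to a bounded convex domain for arbitrarily large $n$.
\end{theorem}
\begin{proof}
The domain $\HH_n(E)$ is the tube of the complete order unit space $M_n(E)_{sa}$. By Corollary~\ref{tube} and Theorem~\ref{RT}, it has a bounded convex realization if and only if $M_n(E)_+^\circ$ admits a gauge-reversing bijection. Both parts now follow from the theorem just quoted.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS01} E.~M. Alfsen and F.~W. Shultz, \emph{State spaces of operator algebras}, Birkh\"auser, Boston, 2001.
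\bibitem{AS03} E.~M. Alfsen and F.~W. Shultz, \emph{Geometry of state spaces of operator algebras}, Birkh\"auser, Boston, 2003.
\bibitem{BKU78} R. Braun, W. Kaup and H. Upmeier, A holomorphic characterization of Jordan C*-algebras, \emph{Math. Z.} 161 (1978), 277--290.
\bibitem{Car35} \'E. Cartan, Sur les domaines born\'es homog\`enes de l'espace de $n$ variables complexes, \emph{Abh. Math. Sem. Univ. Hamburg} 11 (1935), 116--162.
\bibitem{Chu21} C.-H. Chu, Siegel domains over Finsler symmetric cones, \emph{J. Reine Angew. Math.} 778 (2021), 145--169.
\bibitem{Dor80} J. Dorfmeister, Quasisymmetric Siegel domains and the automorphisms of homogeneous Siegel domains, \emph{Amer. J. Math.} 102 (1980), 537--563.
\bibitem{EHO79} D.~E. Evans and H. Hanche-Olsen, The generators of positive semigroups, \emph{J. Funct. Anal.} 32 (1979), 207--212.
\bibitem{Fra89} S. Frankel, Complex geometry of convex domains that cover varieties, \emph{Acta Math.} 163 (1989), 109--149.
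\bibitem{Han57} J. Hano, On Kaehlerian homogeneous spaces of unimodular Lie groups, \emph{Amer. J. Math.} 79 (1957), 885--900.
\bibitem{IK10} H. Ishi and C. Kai, The representative domain of a homogeneous bounded domain, \emph{Kyushu J. Math.} 64 (2010), 35--47.
\bibitem{Kai07} C. Kai, A characterization of symmetric Siegel domains by convexity of Cayley transform images, \emph{Tohoku Math. J.} 59 (2007), 101--118.
\bibitem{Kai08} C. Kai, A characterization of symmetric cones by an order-reversing property of the pseudoinverse maps, \emph{J. Math. Soc. Japan} 60 (2008), 1107--1134.
\bibitem{KN05} C. Kai and T. Nomura, A characterization of symmetric tube domains by convexity of Cayley transform images, \emph{Differential Geom. Appl.} 23 (2005), 38--54.
\bibitem{Kau83} W. Kaup, A Riemann mapping theorem for bounded symmetric domains in complex Banach spaces, \emph{Math. Z.} 183 (1983), 503--529.
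\bibitem{KMO70} W. Kaup, Y. Matsushima and T. Ochiai, On the automorphisms and equivalences of generalized Siegel domains, \emph{Amer. J. Math.} 92 (1970), 475--498.
\bibitem{KU77} W. Kaup and H. Upmeier, Jordan algebras and symmetric Siegel domains in Banach spaces, \emph{Math. Z.} 157 (1977), 179--200.
\bibitem{MT92} N. Mok and I-H. Tsai, Rigidity of convex realizations of irreducible bounded symmetric domains of rank $\ge2$, \emph{J. Reine Angew. Math.} 431 (1992), 91--122.
\bibitem{PS59} I.~I. Piatetski-Shapiro, On a problem proposed by \'E. Cartan, \emph{Dokl. Akad. Nauk SSSR} 124 (1959), 272--273.
\bibitem{RT25} M. Roelands and S. Tiersma, An order-theoretic characterization of JB-algebras, arXiv:2507.09526, 2025.
\bibitem{Sat80} I. Satake, \emph{Algebraic structures of symmetric domains}, Iwanami Shoten and Princeton University Press, 1980.
\bibitem{Sch78} J.~J. Sch\"affer, Orders, gauge, and distance in faceless linear cones. II. Gauge-preserving bijections are cone-isomorphisms, \emph{Arch. Rational Mech. Anal.} 67 (1978), 305--313.
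\bibitem{Suf70} T.~J. Suffridge, The principle of subordination applied to functions of several variables, \emph{Pacific J. Math.} 33 (1970), 241--248.
\bibitem{Tie26} S. Tiersma, An order-theoretic characterization of C*-algebras, arXiv:2604.16904, 2026.
\bibitem{Upm85} H. Upmeier, \emph{Symmetric Banach manifolds and Jordan C*-algebras}, North-Holland, Amsterdam, 1985.
\bibitem{VGPS} \`E.~B. Vinberg, S.~G. Gindikin and I.~I. Piatetski-Shapiro, Classification and canonical realization of complex bounded homogeneous domains, \emph{Trudy Moskov. Mat. Ob\v s\v c.} 12 (1963), 359--388.
\bibitem{Wal18} C. Walsh, Gauge-reversing maps on cones, and Hilbert and Thompson isometries, \emph{Geom. Topol.} 22 (2018), 55--104.
\end{thebibliography}

\end{document}
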